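# Integrability of Rough Almost Complex Structures, and the Beltrami Equation in Several Variables

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION.

The ball of center $x$ and radius $\rho$ in $\mathbf C^n$ is denoted by $B(x,\rho)$. An almost complex structure $J$ close to the standard one $J_{st}$ is given by a small $n\times n$ matrix $A(z)$. Its vector fields of type $(0,1)$ are spanned by
$$X_j=\frac{\partial}{\partial\bar z_j}-\sum_k A_j^k\frac{\partial}{\partial z_k},\qquad j=1,\dots,n .$$
A function $f$ is $J$-holomorphic when
$$\bar\partial_Af:=\sum_j (X_jf)\,d\bar z_j=0.\tag{E}$$
For $n=1$ this is the Beltrami equation. If $A$ is smooth, then $[X_j,X_l]=\sum_kN_{jl}^k\,\partial/\partial z_k$. The array $N(A)=(N^k_{jl})$ is the Nijenhuis tensor $N_J$ written in this frame.

We prove the following results.

**Theorem 1.** *Let $q>1$ and $p>2n$, with $\frac1p+\frac1q<1$. There are positive constants $\epsilon_0,\epsilon_1,c,C$, depending only on $n,p,q$, with the following properties. Let $A$ be measurable on $B(0,1)$, with $|A|\le\epsilon\le\epsilon_0$.*

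*(i) Assume:*

*(H) there are smooth $A_\nu$ with $|A_\nu|\le\epsilon$, such that $A_\nu\to A$ a.e. and $N(A_\nu)\to0$ in $L^q$.*

*Then (E) has a solution $F:B(0,c)\to\mathbf C^n$ with $\|F-\mathrm{id}\|_{W^{1,p}}\le C\epsilon$ and*
$$C^{-1}|z-z'|^{1+C\epsilon}\le|F(z)-F(z')|\le C|z-z'|^{1-C\epsilon}.$$
*Every $W^{1,2}_{loc}$ solution of (E) on an open subset of $B(0,c)$ is a holomorphic function of $F$.*

*(ii) Conversely, assume that (E) has a $W^{1,p}$ solution $F$ with $|F-\mathrm{id}|\le\epsilon_1$ on $B(0,1)$. Then on $B(0,\frac12)$, $A$ is an a.e. limit of smooth $A_\nu$ with $|A_\nu|\le C\epsilon$ and $N(A_\nu)=0$. The convergence is uniform if $A$ is continuous.*

In real coordinates $N_J=\mathcal N(J,\nabla J)$, where $\mathcal N$ is a constant bilinear map. So $N_J$ is defined as a distribution as soon as $J\in H^{1/2}_{loc}$.

**Theorem 2.** *Let $J$ be a continuous almost complex structure on an open subset of $\mathbf R^{2n}$. Assume one of the following:*

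*(a) locally, $J$ is a uniform limit of smooth structures $J_\nu$ with $N_{J_\nu}\to0$ in $L^q$, for some $q>1$;*

*(b) $J\in H^\sigma_{loc}$ for some $\sigma>\frac12$, and $N_J=0$. This includes the case where $J\in W^{1,t}_{loc}$ for some $t>1$, and $N_J=0$ a.e.*

*Then near each point there is a $J$-holomorphic homeomorphism $F$ onto an open subset of $\mathbf C^n$, of class $W^{1,p}$ for all $p<\infty$. Two such maps differ by a biholomorphism. If $J$ is of class $\mathcal C^\alpha$, $0<\alpha<1$, then $F$ is a $\mathcal C^{1,\alpha}$ diffeomorphism. If $J$ is smooth, then $F$ is smooth and $N_J=0$.*

**Theorem 3.** *Let $(X,J)$ be a compact complex manifold, and let $J_\nu$ be smooth complex structures on $X$ that converge uniformly to $J$. Then for large $\nu$ there are diffeomorphisms $\Psi_\nu$ of $X$, converging uniformly to the identity, such that $(\Psi_\nu)_*J_\nu\to J$ in $\mathcal C^\infty$.*

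The exponents in Theorems 1 and 2 cannot be lowered.

**Proposition 4.** *On $\mathbf C^2$ there is a continuous structure $J$, arbitrarily close to $J_{st}$ and of class $W^{1,1}_{loc}\cap H^{1/2}_{loc}$, with the following properties:*

- *$N_J=0$;*
- *$J$ is locally a uniform limit of smooth structures whose Nijenhuis tensors tend to $0$ in $L^1$;*
- *near some points there is no injective $J$-holomorphic map into $\mathbf C^2$ of class $W^{1,2}$.*

Here is the motivation. Rosay [16] studied uniqueness for $J$-holomorphic discs when $J$ is only Hölder continuous. In that setting two different discs can agree on an open set. He recalls in his Appendix why nothing of this kind happens for scalar valued maps. By the theory of the Beltrami equation ([12], [4], [1]), a change of variables reduces the scalar case to ordinary holomorphic functions, even when the coefficient is merely measurable. That is the Newlander–Nirenberg theorem in dimension one, and he stresses that the reduction is confined to the scalar case.

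Theorem 1 gives such a change of variables in every dimension. It asks for no regularity of $A$, only for smallness and for a weak integrability condition, which by (ii) is also necessary.

It follows that the failure of uniqueness in Hölder structures is a matter of non-integrability. A structure of class $\mathcal C^\alpha$, for any $\alpha>0$, has $\mathcal C^{1,\alpha}$ holomorphic coordinates if and only if it satisfies (a). (For the "only if" part, mollify the coordinates.) In that case $J$-holomorphic discs are ordinary holomorphic discs in these coordinates. Two of them that agree on a set with an accumulation point are then equal.

**Comments.**

1) The theorem of Newlander and Nirenberg [13] was extended to $\mathcal C^{1,\alpha}$ structures by Nijenhuis and Woolf [14]. Other proofs are due to Malgrange [11] and Webster [18], and the optimal regularity of the coordinates is studied in [17]. The closest earlier result that I know is that of Hill and Taylor [7]. They treat a class of Hölder continuous structures with additional Sobolev regularity, which contains $\mathcal C^\alpha$ for $\alpha>\frac12$. Theorem 2 needs no modulus of continuity, and Theorem 1 needs no continuity. To my knowledge, Theorem 1 is new even for a smooth $A$ with $N(A)=0$. Its content then is that the size of the chart and the estimates depend only on $\sup|A|$.

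2) By the last assertion of Theorem 2, integrability of smooth structures is preserved under uniform limits, although $N_J$ involves first derivatives of $J$. By Theorem 3, the results on small deformations of a compact complex manifold hold in the $\mathcal C^0$ topology. Every complex structure uniformly close to $J$ is isomorphic to a member of the Kuranishi family [10]. It is isomorphic to $J$ if $H^1(X,TX)=0$, and it is Kähler if $J$ is Kähler [9].

3) The proof has two parts. A linear argument (Lemma 3) multiplies the error $\bar\partial_Af$ by $C\epsilon$, but on a smaller domain. Simple iteration would exhaust the domain. We cannot work up to the boundary of a pseudoconvex domain either, since Levi forms depend on $\nabla J$.

The lost ground is recovered by gluing approximate charts into larger ones. This multiplies the error by a constant that does not depend on $\epsilon$. Together, the two operations enlarge the charts and decrease the error. We start at an arbitrarily small scale, with the identity as chart, and end at scale one with an arbitrarily small error.

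4) Several ingredients are borrowed. The gluing uses a splitting lemma of Cartan type; see Forstnerič [6], Theorem 4.1. Comparing a map with an affine map at each scale, as in 3.2, goes back to Reifenberg [15] and Campanato. The estimate in 4.2 is a commutator estimate in the manner of [5]. The example in 5.1 rests on the distortion of Cantor sets by quasiconformal maps, which is familiar from removability problems ([2], [3]).

5) For $n\ge2$, boundedness of $J$ is not enough (see 5.2). I do not know whether, as for $n=1$, holomorphic coordinates exist under the sole size condition $\sup\|A\|<1$.

## §1. Linear estimates.

**1.1. Notation.** Fix $p$ and $q$ as in Theorem 1, and set $s=\min\big(2,(\frac1p+\frac1q)^{-1}\big)>1$. We assume that $|A|\le\epsilon\le\epsilon_0$, and $\epsilon_0$ will be decreased finitely many times.

In this section $V\Subset U$ are bounded convex open sets. The notations $a\lesssim b$ and $a=O(b)$ involve constants that depend only on $n,p,q$ and on the domains, up to translation. Set
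$$R_U(f)=\|\bar\partial_Af\|_{L^p(U)} .$$
If $h$ is holomorphic, then $|\bar\partial_A(h\circ F)|\lesssim|dh(F)|\,|\bar\partial_AF|$. This will be used without mention.

For a $(0,1)$-form $r=\sum r_jd\bar z_j$, set
$$\bar\partial_Ar=(X_jr_l-X_lr_j)_{j<l},\qquad \operatorname{div}r=\sum_j\partial r_j/\partial z_j .$$

We need the following standard fact.

(D) *If $g\in L^p(U)$ is a $\bar\partial$-closed $(0,k)$-form, $k\geq 1$, there is $w$ with $\bar\partial w=g$ on $V$ and $\|w\|_{W^{1,p}(V)}\lesssim\|g\|_{L^p(U)}$.*

Indeed, take Hörmander's solution of minimal $L^2$ norm [8], and use interior estimates for the elliptic system $(\bar\partial,\bar\partial^*)$. Since $p>2n$, the $W^{1,p}$ norm controls the sup norm.

**1.2.** The first two lemmas do not use (H).

**Lemma 1.** *Let $r\in W^{1,s}_{loc}(U)$ be either a function, or a $(0,1)$-form with $\operatorname{div}r=0$. Then for $s\le t\le p$,*
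$$\|r\|_{W^{1,t}(V)}\lesssim\|\bar\partial_Ar\|_{L^t(U)}+\|r\|_{L^s(U)} .$$

*Proof.* Let $D=\bar\partial$ on functions, and $D=(\bar\partial,\operatorname{div})$ on forms. In both cases $\Delta w$ is a linear combination of first derivatives of $Dw$. So for compactly supported $w$ we have $\nabla w=S(Dw)$, where $S$ is a Calderón–Zygmund operator.

Take $w=\chi r$, with $\chi$ a cutoff function. Then $Dw=g+M\nabla w$, where $|M|\lesssim\epsilon$ and $|g|\lesssim|\bar\partial_Ar|+|r|$. Hence $\nabla w=\sum_{m\ge0}(SM)^mSg$, and for small $\epsilon_0$ the operator $SM$ has norm at most $\frac12$ on every $L^t$, $s\le t\le p$. This gives the estimate with $\|r\|_{L^t}$ on the right hand side. Sobolev's inequality, applied on finitely many intermediate domains, replaces that norm by $\|r\|_{L^s}$. ∎

**Lemma 2.** *If $f\in W^{1,p}(U)$, there is a holomorphic function $h$ on $V$ with*
$$\sup_V|f-h|\lesssim R_U(f)+\epsilon\sup_U|f| .$$

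*Proof.* We have $|\bar\partial f|\lesssim|\bar\partial_Af|+\epsilon|\nabla f|$. Estimate $\nabla f$ on an intermediate domain by Lemma 1, and apply (D) to $\bar\partial f$. ∎

**1.3.** The next lemma is the only place where integrability is used. Note that (H) is preserved by translations and dilations.

**Lemma 3.** *Assume that (H) holds on $U$. If $f\in W^{1,p}(U)$, there is $f'\in W^{1,p}(V)$ with*
$$\sup_V|f'-f|\lesssim R_U(f),\qquad R_V(f')\lesssim\epsilon R_U(f).$$

*Proof.* Write $R=R_U(f)$. Choose convex sets $V\Subset U_3\Subset U_2\Subset U_1\Subset U$, and $\chi\in\mathcal C_0^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on $U_1$. We write $\bar\partial_A=\bar\partial-A\partial$.

For a compactly supported $(0,1)$-form $\phi$, let $T\phi=4\Delta^{-1}\operatorname{div}\phi$. Then $\operatorname{div}\bar\partial T\phi=\operatorname{div}\phi$, and $\nabla T$ is bounded on $L^p$. By a Neumann series, the equation
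$$\phi=\chi\,\bar\partial_Af+\chi\,A\partial T\phi$$
has a solution with $\|\phi\|_{L^p}\lesssim R$. Set $u=f-T\phi$ and $r=\bar\partial_Au$. On $U_1$ we have $r=\phi-\bar\partial T\phi$. Therefore
$$\operatorname{div}r=0\ \text{ on }U_1,\qquad\|r\|_{L^p(U_1)}+\sup_{U_1}|u-f|\lesssim R .$$

*Claim: $r\in W^{1,s}_{loc}(U_1)$, and $\bar\partial_Ar=0$.*

Carry out the same construction with $A_\nu$ in place of $A$, to get $\phi_\nu,u_\nu,r_\nu$. We have
$$\phi_\nu-\phi=(1-\chi A_\nu\partial T)^{-1}\big[\chi(A_\nu-A)\partial(T\phi-f)\big].$$
This tends to $0$ in $L^p$ by dominated convergence. So $u_\nu\to u$ in $W^{1,p}(U_1)$, and $r_\nu\to r$ in $L^p(U_1)$.

On $U_1$, $u_\nu$ solves the elliptic equation $\operatorname{div}\bar\partial_{A_\nu}u_\nu=0$, whose coefficients are smooth. So $u_\nu$ is smooth there, and
$$\bar\partial_{A_\nu}r_\nu=N(A_\nu)\,\partial u_\nu .$$
By Hölder's inequality this tends to $0$ in $L^s(U_1)$. By Lemma 1 applied to $A_\nu$, the forms $r_\nu$ are bounded in $W^{1,s}_{loc}$. So $\nabla r_\nu\to\nabla r$ weakly in $L^s_{loc}$. Since $A_\nu\to A$ boundedly and a.e., $\bar\partial_{A_\nu}r_\nu$ tends weakly to $\bar\partial_Ar$. The claim follows.

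Lemma 1 now gives $\|r\|_{W^{1,p}(U_2)}\lesssim R$. Since $\bar\partial_Ar=0$, we get $\|\bar\partial r\|_{L^p(U_2)}\lesssim\epsilon R$.

Apply (D) twice. First solve $\bar\partial w=\bar\partial r$ on $U_3$, with $\|w\|_{L^p}\lesssim\epsilon R$. Then solve $\bar\partial v=r-w$ on $V$, with $\|v\|_{W^{1,p}}\lesssim R$. The function $f'=u-v$ satisfies $\bar\partial_Af'=w+A\partial v$, and it has the required properties. ∎

## §2. Approximate atlases.

**2.1. Definitions.** A *box* is a product of $2n$ open intervals in $\mathbf R^{2n}=\mathbf C^n$. The cube of center $x$ and half side $a$ is denoted by $Q(x,a)$. If $U$ is a box, $U_{-t}$ is the box obtained by moving each face inwards by $t$. Set $\ell=1000n$. Only finitely many shapes of boxes will occur, so all constants depend only on $n,p,q$.

We shall often use the following consequence of Brouwer's theorem. If $F$ is continuous and $|F-\mathrm{id}|\le\delta$ on $\overline{B(w,\delta)}$, then $w=F(z)$ for some $z$ in that ball. Also, a holomorphic map that is uniformly close to the identity on a box has, on a smaller box, a holomorphic inverse and bounded derivatives.

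Let $\Omega$ be a cube. Consider a family of maps $F_x\in W^{1,p}(Q(x,\ell),\mathbf C^n)$, $x\in\Omega$, with $|F_x-\mathrm{id}|\le\delta$, where $\delta$ is small.

A map $G$, defined on a box $U$, is *$\lambda$-subordinate* to the family if the following holds. For each $y\in\Omega$ with $Q(y,2)\subset U$, there is a holomorphic map $h:Q(y,1)\to\mathbf C^n$ such that
$$|G(z)-h(F_y(z))|\le\lambda\quad\text{whenever }F_y(z)\in Q(y,1).$$

The family is a *$(\delta,\eta)$-atlas of mesh $1$ over $\Omega$* if, for every $x\in\Omega$, $R_{Q(x,\ell)}(F_x)\le\eta$ and $F_x$ is $\eta$-subordinate to the family. An atlas of mesh $\rho$ is one that becomes an atlas of mesh $1$ when source and target are dilated by $1/\rho$. The maps $F_x$ are not required to be injective.

There is a constant $C_0$ such that, for every mesh, the maps $F_x=\mathrm{id}$ form a $(0,C_0\epsilon)$-atlas.

**2.2. Transition maps.** Fix an atlas of mesh $1$.

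**Lemma 4.** *Let $F$ and $G$ be continuous and $\lambda$-subordinate on a box $U\subset\Omega$. Assume that both are within $\delta'$ of the identity, and that $\delta,\delta',\lambda$ are small. Then there is a holomorphic map $h$ on $U_{-4}$ with*
$$|h-\mathrm{id}|\lesssim\delta+\delta'+\lambda,\qquad |G-h\circ F|\lesssim\lambda\ \text{ on }U_{-5}.$$

*Proof.* For $y\in U_{-2}$, let $a_y$ and $b_y$ be the holomorphic maps attached to $F$ and $G$ by the definition. Every point of $Q(y,1)$ is a value of $F_y$. So $a_y$ and $b_y$ are within $\delta+\delta'+\lambda$ of the identity on $Q(y,1)$. The map $k_y=b_y\circ a_y^{-1}$ is therefore defined on $Q(y,\frac34)$, and
$$G=k_y\circ F+O(\lambda)\quad\text{on }Q(y,\tfrac12).\tag{1}$$

Each point of $Q(y,\frac14)\cap Q(y',\frac14)$ is of the form $F(z)$, with $z\in Q(y,\frac12)\cap Q(y',\frac12)$. By (1), $k_y-k_{y'}=O(\lambda)$ on $Q(y,\frac14)\cap Q(y',\frac14)$.

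Take a fixed finite partition of unity $(\chi_y)$ on $U_{-3}$, with $\chi_y$ supported in $Q(y,\frac14)$, and set $k=\sum\chi_yk_y$. Then $\bar\partial k=O(\lambda)$. By (D), $k$ is within $O(\lambda)$ of a holomorphic map $h$ on $U_{-4}$. The last estimate follows from (1). ∎

**2.3. From one scale to the next.**

**Lemma 5.** *There are constants $\delta_0>0$ and $C_1$ with the following property. Assume (H), and assume that there is a $(\delta,\eta)$-atlas of mesh $\rho$ over $\Omega$, with $\delta\le\delta_0$ and $\eta\le C_0\epsilon$. Then there is a $(C_1\epsilon,\,C_1\epsilon\eta)$-atlas of mesh $\frac32\rho$ over $\Omega_{-2\ell\rho}$.*

*Proof.* We may take $\rho=1$. Say that a $W^{1,p}$ map $G$ on a box $U$ is a *chart* if
$$|G-\mathrm{id}|\lesssim\delta+\epsilon,\qquad R_U(G)\lesssim\eta,\qquad G\text{ is }O(\eta)\text{-subordinate}.$$
The maps $F_x$ are charts.

Let $G$ be a chart on $U$, and let $\alpha$ be holomorphic and $O(\delta+\epsilon)$-close to the identity on $U_{-t}$. Then $\alpha\circ G$ is a chart on $U_{-t-2}$. For the subordination, replace $h$ by $\alpha\circ h$.

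The constants in the definition of a chart will increase a bounded number of times. We choose $\delta_0$ and $\epsilon_0$ so small that all the maps involved stay close to the identity. The constants then do not depend on $\delta$, $\eta$ or $\epsilon$.

*Step 1: gluing.* Let $G_1,G_2$ be charts on two boxes $U^1,U^2\subset\Omega$. Assume that the boxes are translates of each other in a coordinate direction, and that $W=U^1\cap U^2$ has width $60$ in that direction.

By Lemma 4 there is a holomorphic map $\gamma$ on $W_{-4}$, which is $O(\delta+\epsilon)$-close to the identity, such that $G_2=\gamma\circ G_1+O(\eta)$ on $W_{-5}$. By Lemma 7 in the Appendix, there are holomorphic maps $\alpha$ on $U^1_{-5}$ and $\beta$ on $U^2_{-5}$, also $O(\delta+\epsilon)$-close to the identity, with $\alpha=\beta\circ\gamma$ on $W_{-6}$.

Then $G_1'=\alpha\circ G_1$ and $G_2'=\beta\circ G_2$ are charts on $U^1_{-7}$ and $U^2_{-7}$, and
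$$G_1'-G_2'=O(\eta)\quad\text{on }W_{-7}.$$
Let $\chi$ be a smooth function of the coordinate in question that passes from $1$ to $0$ inside $W_{-7}$. On $(U^1\cup U^2)_{-7}$, set $G=\chi G_1'+(1-\chi)G_2'$. We have
$$\bar\partial_AG=\chi\,\bar\partial_AG_1'+(1-\chi)\,\bar\partial_AG_2'+(G_1'-G_2')\,\bar\partial_A\chi ,$$
so $R(G)\lesssim\eta$. Moreover $G-G_i'=O(\eta)$ on $U^i_{-7}$, and every cube $Q(y,2)$ contained in the union lies in one of these two boxes. So $G$ is a chart.

This operation replaces one half side $a$ by $2a-37$, and decreases the others by $7$. Start from the cubes $Q(y,\ell)$, and perform it once in each of the $2n$ directions. All the half sides are then at least $2\ell-79n>1.9\,\ell$. So for each $x\in\Omega_{-2\ell}$ we obtain a chart $G_x$ on $Q(x,1.9\,\ell)$.

*Step 2: return to the identity.* Apply Lemma 2 to $G_x-x$. We get a holomorphic map $h$ on $Q(x,1.85\,\ell)$ with
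$$|G_x-h|\lesssim\eta+\epsilon\lesssim\epsilon .$$
In particular $h$ is $O(\delta+\epsilon)$-close to the identity. Replace $G_x$ by $h^{-1}\circ G_x$. This is a chart on $Q(x,1.8\,\ell)$, and now $|G_x-\mathrm{id}|\lesssim\epsilon$. The parameter $\delta$ has disappeared from the estimates.

*Step 3: decreasing the error.* By Lemma 3 there is a map $G_x'$ on $Q(x,1.7\,\ell)$ with
$$|G'_x-G_x|\lesssim\eta,\qquad R(G_x')\lesssim\epsilon\eta .$$
It is still $O(\eta)$-subordinate to the old atlas, and $|G'_x-\mathrm{id}|\lesssim\epsilon$.

*Step 4: the new transition maps.* Let $x,y\in\Omega_{-2\ell}$, with $Q(y,3)\subset Q(x,1.5\,\ell)$. Apply Lemma 4 on $Q(y,20)$. It gives a holomorphic map $h$ on $Q(y,16)$ such that $g=G_x'-h\circ G_y'$ satisfies, on $Q(y,14)$,
$$|g|\lesssim\eta,\qquad R(g)\lesssim\epsilon\eta .$$
By Lemma 2 there is a holomorphic map $k$ on $Q(y,10)$ with $|g-k|\lesssim\epsilon\eta$. In particular $|k|\lesssim\eta$. Since $|G_y'-\mathrm{id}|\lesssim\epsilon$, Cauchy's estimates give $|k\circ G_y'-k|\lesssim\epsilon\eta$ on $Q(y,5)$. Hence
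$$|G_x'-(h+k)\circ G_y'|\lesssim\epsilon\eta\quad\text{on }Q(y,5).$$

The restrictions of the maps $G_x'$ to the cubes $Q(x,1.5\,\ell)$ form the required atlas. ∎

## §3. Proof of Theorem 1.

**3.1. Existence.** Take $\epsilon_0$ so small that $C_1\epsilon_0\le\min(\delta_0,\frac12)$. Let $a=\frac1{2\sqrt{2n}}$ and $\rho=\frac a{10\ell}$.

Given $m$, start with the atlas $F_x=\mathrm{id}$, of mesh $(\frac23)^m\rho$, over $Q(0,a)$. All its cubes lie in $B(0,1)$. Apply Lemma 5 $m$ times. The total amount by which the faces of the cube move inwards is at most $2\ell\rho\sum_{j\ge1}(\frac23)^j<a$. We end with a $(C_1\epsilon,\,2^{-m}C_0\epsilon)$-atlas of mesh $\rho$, over a cube that contains $0$.

Thus we have maps $F^m$ on $Q(0,\ell\rho)$ with
$$|F^m-\mathrm{id}|\lesssim\epsilon,\qquad R(F^m)\lesssim2^{-m}\epsilon .$$
Since $|\bar\partial_A\,\mathrm{id}|\lesssim\epsilon$, Lemma 1 gives $\|F^m-\mathrm{id}\|_{W^{1,p}}\lesssim\epsilon$ on $B(0,5c)$, where $c=\ell\rho/10$. A weak limit $F$ of a subsequence solves (E) and satisfies the same estimate.

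**3.2. Injectivity.**

**Lemma 6.** *There are constants $\theta\in(0,\frac12)$, $\delta_1\in(0,\frac\theta2)$ and $C_2$ with the following property. Let $C_2\epsilon\le\delta\le\delta_1$. Let $F$ be a $W^{1,p}$ solution of (E) on $B(x,\rho)$, with $|F(z)-F(x)-(z-x)|\le\delta\rho$. Then there are $\mathbf C$-linear maps $L_k$, $k\geq 0$, with $\|L_k^{\pm1}\|\le(1+C_2\delta)^k$ and*
$$|L_k(F(z)-F(x))-(z-x)|\le\delta\theta^k\rho\quad\text{on }B(x,\theta^k\rho).$$

*Proof.* The equation is preserved when $F$ is composed on the left with a $\mathbf C$-affine map. So it is enough to do the step from $k=0$ to $k=1$, with $x=F(x)=0$ and $\rho=1$.

By Lemma 2, $F=h+O(\epsilon)$ on $B(0,\frac12)$, with $h$ holomorphic. We have $|h-\mathrm{id}|\lesssim\delta$. Let $L_1=dh(0)^{-1}=1+O(\delta)$. On $B(0,\theta)$,
$$|L_1F(z)-z|\le C(\delta\theta^2+\epsilon).$$
Choose $\theta$ with $C\theta\le\frac12$, then $C_2\ge2C/\theta$. ∎

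Apply the lemma to the map of 3.1, with $x\in B(0,c)$, $\rho=3c$, and $\delta$ a constant multiple of $\epsilon$. If $\theta^{k+1}\rho\le|z-x|<\theta^k\rho$, then
$$\tfrac12|z-x|\le|L_k(F(z)-F(x))|\le2|z-x| .$$
Since $(1+C_2\delta)^k\lesssim|z-x|^{-C\epsilon}$, the two Hölder bounds of Theorem 1 follow. By invariance of domain, $F$ is a homeomorphism of $B(0,c)$ onto an open set.

**3.3. All solutions are holomorphic functions of $F$.** Let $f\in W^{1,2}_{loc}$ solve (E). By Lemma 1, $f\in W^{1,p}_{loc}$. So $h=f\circ F^{-1}$ is continuous.

Let $\psi$ be a test form of type $(n,n-1)$ on the domain of $h$. Since $p>2n$, the change of variables formula and Stokes' formula are valid, and
$$\int h\,\bar\partial\psi=\int h\,d\psi=\pm\int f\,F^*d\psi=\mp\int df\wedge F^*\psi .$$
The form $F^*\psi$ contains the factor $dF_1\wedge\dots\wedge dF_n$. At almost every point, the $n+1$ covectors $df,dF_1,\dots,dF_n$ belong to the annihilator of $X_1,\dots,X_n$, which has dimension $n$. So the integrand vanishes, and $h$ is holomorphic. This proves (i).

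**3.4. The converse.** Choose $\epsilon_1$ so that Lemma 6 applies at every $x\in B(0,\frac12)$, with $\rho=\frac14$ and a fixed small $\delta$. Let $t=\theta^k\rho/2$. A superscript $t$ will denote convolution with a standard mollifier $\kappa_t$ supported in $B(0,t)$.

Fix $x$, and set $G=L_k(F-F(x))+x$. By Lemma 6, and by Lemma 1 rescaled, the $L^p$ mean of $|dG-1|$ over $B(x,t)$ is $O(\delta)$. So $dG^t(x)=1+O(\delta)$, and $dF^t(x)$ is invertible.

Thus $F^t$ is a local diffeomorphism, and $(F^t)^*J_{st}$ is a smooth integrable structure. Its matrix $A_t$ is determined by $\bar\partial F^t=A_t\partial F^t$, or equally by $\bar\partial G^t=A_t\partial G^t$. Since $\bar\partial G=A\partial G$,
$$(A_t(x)-A(x))\,\partial G^t(x)=\big((A-A(x))\,\partial G\big)^t(x).$$
By the Cauchy–Schwarz inequality,
$$|A_t(x)-A(x)|^2\lesssim t^{-2n}\int_{B(x,t)}|A-A(x)|^2 .$$
So $|A_t|\lesssim\epsilon$, and $A_t\to A$ at the Lebesgue points of $A$. The convergence is uniform if $A$ is continuous. This proves (ii). ∎

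## §4. Proof of Theorems 2 and 3.

**4.1. Theorem 2 under hypothesis (a).** Choose $p>2n$ with $\frac1p+\frac1q<1$. After a real linear change of variables, $J=J_{st}$ at the given point. On a small ball, the matrices of $J$ and of $J_\nu$, for large $\nu$, are then as small as we wish. After a dilation, Theorem 1 gives $F$.

The same normalization can be made at any other point. Lemma 1 then shows that $F\in W^{1,p}_{loc}$ for every finite $p$. By 3.3, any other $J$-holomorphic homeomorphism of this class is locally $h\circ F$, with $h$ holomorphic and injective, hence biholomorphic.

The components of $F$ solve the elliptic equation in divergence form $\operatorname{div}\bar\partial_Af=0$. By Schauder theory, $F\in\mathcal C^{1,\alpha}$ if $J\in\mathcal C^\alpha$, and $F$ is smooth if $J$ is smooth.

Suppose that $J\in\mathcal C^\alpha$, and take the ball so small that $C\epsilon<\alpha$. If $dF(x)$ had a kernel, we would have $|F(z)-F(x)|=O(|z-x|^{1+\alpha})$ along a line. This contradicts the lower bound in Theorem 1. So $F$ is a diffeomorphism, and $J=F^*J_{st}$. If $J$ is smooth, it follows that $N_J=0$.

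**4.2. Hypothesis (b) implies (a).** We work on a relatively compact subset, and we may assume that $\sigma<1$. Let $J^t=J*\kappa_t$, and set
$$e_t(x)=t^{-2n}\iint_{B(x,2t)\times B(x,2t)}\frac{|J(y)-J(y')|^2}{|y-y'|^{2n+1}}\,dy\,dy' .$$
Fix $x$, and let $H=J-J^t(x)$. By Poincaré's inequality, the mean of $|H|^2$ over $B(x,2t)$ is $O(te_t(x))$.

Since $\mathcal N(J,\nabla J)=0$,
$$\mathcal N(J^t,\nabla J^t)(x)=-\big\langle\mathcal N(H,\nabla H),\kappa_t(x-\cdot)\big\rangle=O(e_t(x)).$$
For $t=1$ the last estimate is the duality between $H^{1/2}$ and $H^{-1/2}$. The general case follows by scaling.

The matrix $J^t$ is not quite a complex structure. Let $S=(J^t)^2+1$. Since $J^2=-1$,
$$S(x)=-(H^2*\kappa_t)(x),\qquad\nabla S(x)=-(H^2*\nabla\kappa_t)(x).$$
So $|S|\lesssim te_t$ and $|\nabla S|\lesssim e_t$. Also $S\to0$ uniformly, because $J$ is continuous. Hence $J_t=J^t(1-S)^{-1/2}$ is a smooth almost complex structure, and $J_t\to J$ uniformly. Using $|\nabla J^t|\lesssim1/t$, we get
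$$|J_t-J^t|\lesssim te_t,\qquad|\nabla(J_t-J^t)|\lesssim e_t .$$
Therefore $|N_{J_t}|\lesssim e_t$. By Minkowski's inequality,
$$\|N_{J_t}\|_{L^q}\lesssim\int_{|\xi|<4t}\|J(\cdot+\xi)-J\|^2_{L^{2q}}\,\frac{d\xi}{|\xi|^{2n+1}} .\tag{2}$$

Since $J$ is bounded and belongs to $H^\sigma$, we have $\|J(\cdot+\xi)-J\|^2_{L^{2q}}\lesssim|\xi|^{2\sigma/q}$. So the right hand side of (2) tends to $0$ if $1<q<2\sigma$. This proves (a).

Finally, a bounded $J\in W^{1,t}$, with $1<t\le2$, satisfies $\|J(\cdot+\xi)-J\|_{L^2}^2\lesssim|\xi|^t$. So it belongs to $H^\sigma$ for all $\sigma<t/2$, and the distribution $N_J$ is the function computed pointwise. ∎

**4.3. Proof of Theorem 3.** Choose finitely many $J$-holomorphic charts $\varphi_i$ onto $B(0,1)$, such that the sets $\varphi_i^{-1}(B(0,\frac c2))$ cover $X$. Apply Theorem 1 to $J_\nu$ in each of them, with a constant sequence in (H). We get smooth $J_\nu$-holomorphic charts $F_{i,\nu}$ on $\varphi_i^{-1}(B(0,c))$, which converge uniformly to $\varphi_i$.

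The transition maps $F_{i,\nu}\circ F_{j,\nu}^{-1}$ are holomorphic, and they converge locally uniformly to $\varphi_i\circ\varphi_j^{-1}$. So they converge with all their derivatives.

Embed $X$ smoothly in some $\mathbf R^M$, and let $\pi$ be a smooth retraction of a neighborhood of $X$ onto $X$. Choose $\chi_i\in\mathcal C_0^\infty(B(0,c))$ with $\sum\chi_i\circ\varphi_i=1$. For large $\nu$, set
$$\Psi_\nu=\pi\Big(\sum_i(\chi_i\,\varphi_i^{-1})\circ F_{i,\nu}\Big),$$
where each term is extended by $0$.

Then $\Psi_\nu\to\mathrm{id}$ uniformly, and $\Psi_\nu\circ F_{j,\nu}^{-1}\to\varphi_j^{-1}$ in $\mathcal C^\infty$ on compact subsets of $B(0,c)$. So $\Psi_\nu$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. Locally,
$$(\Psi_\nu)_*J_\nu=(\Psi_\nu\circ F_{j,\nu}^{-1})_*J_{st},$$
and this converges to $J$ in $\mathcal C^\infty$. ∎

## §5. Examples (proving Proposition 4).

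**5.1.** We use coordinates $(z,w)$ on $\mathbf C^2$. The structure is given by
$$X_1=\frac{\partial}{\partial\bar z}-\mu(z)\frac{\partial}{\partial z},\qquad X_2=\frac{\partial}{\partial\bar w}-b(z)\frac{\partial}{\partial w}.$$
Formal integrability means that $X_1b=0$. We shall construct a continuous $W^{1,1}$ solution $b$ of this Beltrami equation that is not a holomorphic function of the corresponding quasiconformal coordinate. In this section constants may depend on the integer $k_0$ chosen below, except those in the estimates of size $1/k$.

*Two Cantor sets.* For $k\ge k_0$, with $k_0$ large, let
$$d_k=4^{-k}k^{-2},\qquad D_k=4^{-k}k^3 .$$
In the $z$-plane, start with one square of side $d_{k_0}$. In each square of generation $k$, place four squares of side $d_{k+1}$, concentric with its four quarters. This defines a Cantor set $K$. It has length zero, since $4^kd_k\to0$. The same construction with the sides $D_k$ gives a Cantor set $K'$ in the $\zeta$-plane. A *frame* of generation $k$ is a square of generation $k$ with its four subsquares removed.

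Both $d_{k+1}/d_k$ and $D_{k+1}/D_k$ are equal to $\frac14+O(\frac1k)$. So each frame can be mapped onto the corresponding frame by a diffeomorphism with two properties:

- Near the boundary of each of the five squares, it is the homothety or translation onto the corresponding square.
- After both frames are scaled to unit size, it is $O(\frac1k)$-close to the identity in $\mathcal C^2$.

(Interpolate between these affine maps with fixed cutoff functions.) Use the affine map outside the first square. The pieces define a homeomorphism $\varphi$ of $\mathbf C$ with $\varphi(K)=K'$. It is quasiconformal, because sets of length zero are removable for quasiconformal homeomorphisms.

The Beltrami coefficient of $\varphi$ is $\mu=\sum\mu_k$, where $\mu_k$ is smooth and supported in the frames of generation $k$, and
$$|\mu_k|\lesssim\frac1k,\qquad|\nabla\mu_k|\lesssim\frac1{kd_k}.$$
So $\mu$ is continuous, and it is small if $k_0$ is large. The frames of generation $k$ have total area $O(4^kd_k^2)$. Hence
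$$\|\nabla\mu_k\|_{L^1}\lesssim k^{-3},\qquad\|\mu_k\|_{H^{1/2}}^2\lesssim\|\mu_k\|_{L^2}\|\mu_k\|_{H^1}\lesssim k^{-4}.$$
It follows that $\mu\in W^{1,1}\cap H^{1/2}$.

*The function $b$.* Let $\tau$ be the probability measure on $K'$ that gives equal mass to all squares of the same generation. Let $g$ be a small multiple of its Cauchy transform. A disc of radius $D_k$ has mass $O(4^{-k})$. So $g$ is bounded and continuous, and its oscillation on such a disc is at most a constant times
$$\sum_{j\ge k}\frac{4^{-j}}{D_j}+D_k\sum_{j\le k}\frac{4^{-j}}{D_j^2}\lesssim k^{-2}.$$
The function $g$ is holomorphic off $K'$, and $|g'|\lesssim4^{-k}D_k^{-2}$ on the frames of generation $k$. It is not holomorphic near any point of $K'$, since $\bar\partial g$ is a nonzero multiple of $\tau$.

Set $b=g\circ\varphi$. Then $X_1b=0$ off $K$. On the frames of generation $k$ we have $|\nabla\varphi|\lesssim D_k/d_k$. So the integral of $|\nabla b|$ over these frames is $O(d_k/D_k)=O(k^{-5})$. Almost every horizontal or vertical line misses $K$. Hence $b\in W^{1,1}_{loc}$.

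The map $\varphi$ sends discs of radius $d_k$ into discs of radius $O(D_k)$. So $b$ has modulus of continuity $O(\log^{-2}\frac1{|\xi|})$. Locally, therefore,
$$\|b(\cdot+\xi)-b\|_{L^2}^2\le\|b(\cdot+\xi)-b\|_{L^\infty}\|b(\cdot+\xi)-b\|_{L^1}\lesssim|\xi|\log^{-2}\tfrac1{|\xi|}.$$
This shows that $b\in H^{1/2}_{loc}$.

Thus $J$ is continuous, close to $J_{st}$, and of class $W^{1,1}_{loc}\cap H^{1/2}_{loc}$. It is smooth and integrable off $K\times\mathbf C$. So $N_J=0$ a.e., and hence as a distribution. By (2) with $q=1$, the structures $J_t$ of 4.2 satisfy $N_{J_t}\to0$ in $L^1_{loc}$.

*There are no coordinates.* Let $f\in W^{1,2}$ solve $X_1f=X_2f=0$ on a bidisc centered at a point of $K\times\mathbf C$. The coefficients do not depend on $w$. So a mollification $\tilde f$ of $f$ in the variable $w$ is again a solution, and so are its derivatives in $w$.

For fixed $w$, the functions $\tilde f_w$ and $\tilde f_{\bar w}$ are $W^{1,2}$ solutions of the Beltrami equation in $z$. By Stoïlow's factorization [3], they are holomorphic functions of $\zeta=\varphi(z)$. They satisfy $\tilde f_{\bar w}=g(\zeta)\tilde f_w$.

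If $\tilde f_w\not\equiv0$, then $g$ is meromorphic near a point of $K'$. Being continuous, it is holomorphic there, which is false. So $\tilde f_w=\tilde f_{\bar w}=0$, and $f$ does not depend on $w$. This proves Proposition 4. ∎

**5.2. A bounded structure.** Let $n\ge2$, and let $J$ be the pull-back of $J_{st}$ by the inversion $z\mapsto z/|z|^2$. Then $J$ is smooth and integrable off the origin, and homogeneous of degree $0$. So it is bounded, it belongs to $W^{1,t}_{loc}$ for $t<2n$, and $N_J=0$.

A continuous $J$-holomorphic function near $0$ corresponds to a bounded holomorphic function outside a ball of $\mathbf C^n$. It is constant, by the theorems of Hartogs and Liouville. So, in contrast with dimension one, boundedness cannot replace continuity in Theorem 2(b).

## §6. Appendix.

For completeness we prove the special case of the splitting lemma that was used in §2. The method is the usual one, cf. [6].

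**Lemma 7.** *Let $U^1,U^2$ be boxes that are translates of each other in a coordinate direction. Assume that all sides of $W=U^1\cap U^2$ have length at least $10$. Let $\gamma:W\to\mathbf C^n$ be holomorphic, with $|\gamma-\mathrm{id}|\le\delta$, where $\delta$ is small enough. Then there are holomorphic maps $\alpha$ on $U^1_{-1}$ and $\beta$ on $U^2_{-1}$, both $O(\delta)$-close to the identity, such that $\alpha=\beta\circ\gamma$ on $W_{-2}$.*

*Proof.* We may assume that $U^2$ lies to the right of $U^1$ in the direction of $\operatorname{Re}z_1$. Let $t_m=\frac12-2^{-m-1}$ and $d=t_{m+1}-t_m$. Set $\gamma_0=\gamma$. Suppose that $\gamma_m=\mathrm{id}+c_m$ is holomorphic on $W_{-t_m}$, with $|c_m|\le\delta_m$.

Write Cauchy's formula for $c_m$ in the variable $z_1$, on the boundary of the rectangle that corresponds to $W_{-t_m-d/4}$. Cut this contour into its right and left halves. We obtain $c_m=a_m-b_m$, where $a_m$ is holomorphic on $U^1_{-t_m-d/2}$, $b_m$ is holomorphic on $U^2_{-t_m-d/2}$, and
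$$|a_m|+|b_m|\lesssim\delta_m/d .$$

If $\delta_m/d^2$ is small, the map
$$\gamma_{m+1}=(\mathrm{id}+b_m)\circ\gamma_m\circ(\mathrm{id}+a_m)^{-1}$$
is defined on $W_{-t_{m+1}}$. At the point $z=w+a_m(w)$ we have
$$\gamma_{m+1}(z)-z=b_m(w+c_m(w))-b_m(w)=O(\delta_m^2/d^2).$$
So we may take $\delta_{m+1}=C4^m\delta_m^2$. For small $\delta$ the induction continues indefinitely, and $\sum_m4^m\delta_m\lesssim\delta$.

The compositions
$$\alpha_m=(\mathrm{id}+a_m)\circ\dots\circ(\mathrm{id}+a_0),\qquad\beta_m=(\mathrm{id}+b_m)\circ\dots\circ(\mathrm{id}+b_0)$$
converge uniformly on $U^1_{-1}$ and $U^2_{-1}$, to maps $\alpha$ and $\beta$ that are $O(\delta)$-close to the identity. On $W_{-2}$ we have $\beta_m\circ\gamma=\gamma_{m+1}\circ\alpha_m$. Let $m\to\infty$. ∎

## REFERENCES.

[1] L. Ahlfors, L. Bers. Riemann's mapping theorem for variable metrics. Ann. of Math. **72** (1960), 385–404.

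[2] K. Astala. Area distortion of quasiconformal mappings. Acta Math. **173** (1994), 37–60.

[3] K. Astala, T. Iwaniec, G. Martin. *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane.* Princeton University Press (2009).

[4] B.V. Bojarski. Generalized solutions of a system of differential equations of the first order and elliptic type with discontinuous coefficients. Mat. Sb. **43** (1957), 451–503.

[5] P. Constantin, W. E, E.S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. Comm. Math. Phys. **165** (1994), 207–209.

[6] F. Forstnerič. Noncritical holomorphic functions on Stein manifolds. Acta Math. **191** (2003), 143–189.

[7] C.D. Hill, M. Taylor. Integrability of rough almost complex structures. J. Geom. Anal. **13** (2003), 163–172.

[8] L. Hörmander. $L^2$ estimates and existence theorems for the $\bar\partial$ operator. Acta Math. **113** (1965), 89–152.

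[9] K. Kodaira, D.C. Spencer. On deformations of complex analytic structures, III. Ann. of Math. **71** (1960), 43–76.

[10] M. Kuranishi. On the locally complete families of complex analytic structures. Ann. of Math. **75** (1962), 536–577.

[11] B. Malgrange. Sur l'intégrabilité des structures presque-complexes. Symposia Mathematica II, Academic Press (1969), 289–296.

[12] C.B. Morrey. On the solutions of quasi-linear elliptic partial differential equations. Trans. Amer. Math. Soc. **43** (1938), 126–166.

[13] A. Newlander, L. Nirenberg. Complex analytic coordinates in almost complex manifolds. Ann. of Math. **65** (1957), 391–404.

[14] A. Nijenhuis, W.B. Woolf. Some integration problems in almost-complex and complex manifolds. Ann. of Math. **77** (1963), 424–489.

[15] E.R. Reifenberg. Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type. Acta Math. **104** (1960), 1–92.

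[16] J.-P. Rosay. Uniqueness in rough almost complex structures, and differential inequalities. Ann. Inst. Fourier **60** (2010), 2261–2273; arXiv:0911.0668.

[17] B. Street. Sharp regularity for the integrability of elliptic structures. J. Funct. Anal. **278** (2020), 108290.

[18] S.M. Webster. A new proof of the Newlander–Nirenberg theorem. Math. Z. **201** (1989), 303–316.

AMS classification: Primary 32Q60. Secondary 32G05, 32Q65, 35N10, 30C62.

Key words: Newlander–Nirenberg theorem, Beltrami equation, rough almost complex structures, uniqueness.
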